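\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{The roughening transition for polaron path measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For Brownian motion in $\R^d$ with a bounded self-interaction of polaron
type, we prove that the roughening transition predicted by Spohn takes
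place: the effective mass is finite at weak coupling and infinite beyond a
critical coupling. For interactions $g(t)V(x)$ with
$g(t)\asymp(1+t)^{-\gamma}$, $\gamma>1$, this happens if and only if (i)
$d\ge2$ and $\gamma<2$, or (ii) $d=1$ and $3/2<\gamma<2$. At strong
coupling the mean square displacement is then bounded. If the range of the
interaction grows like a power of the time lag, as it does for a field with
dispersion relation $|k|^\nu$, we obtain the phase diagram up to one
boundary line, together with the exact order of the displacement in the
self-trapped regime.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to decide when a quantum particle coupled to a
gapless Bose field is {\it self-trapped}, and in particular whether its
effective mass can become infinite at a finite value of the coupling
constant (see \cite{GL} for a review of this question).

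Once the field is integrated out, the particle is described by a Brownian
path $X$ with a retarded self-interaction $\alpha W(t-s,X_t-X_s)$. The
effective mass is the reciprocal of the diffusion constant $D(\alpha)$ of
this path \cite{Sp2}. In 1986 Spohn \cite{Sp1} viewed the path as a
one-dimensional interface with long-range forces and predicted a {\it
roughening transition}: if $W$ decays slowly enough in time, $D(\alpha)$
should vanish beyond a critical coupling. For fields with a power-law
dispersion relation a related prediction was made by Fisher and Zwerger
\cite{FZ} on variational grounds.

Most rigorous work concerns the diffusive side. Central limit theorems are
known when the interaction between the past and the future is uniformly
bounded (see, e.g., \cite{BS}, \cite{BP}), and for the Fr\"ohlich polaron
\cite{MV}, \cite{BP}. In the opposite direction, the closest work is that of
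Betz, Schmidt and Sellke \cite{BSS}, who obtained subdiffusive variance
bounds for long-range interactions that grow with the distance. A field with
a square integrable form factor, however, produces a {\it bounded}
interaction, which exerts almost no force between distant parts of the path.
To our knowledge the predicted transition had not been proved for any such
interaction.

Our starting point is an idea of Albeverio, Lakaev, Makarov and Muminov
\cite{ALMM}. They observed that a conditionally negative definite
dispersion relation with $\varepsilon(0)=0$ satisfies
\begin{equation}\label{almm}
\frac{\varepsilon(p+q)+\varepsilon(p-q)}{2}\le\varepsilon(p)+\varepsilon(q),
\end{equation}
and they used the defect in this inequality, a form of the {\it excess mass}
phenomenon, to bind two lattice particles. The polaron action is
conditionally negative definite as a function of the path. It turns out that
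\eqref{almm} is then inherited by the logarithm of the characteristic
functional of the {\it interacting} path, at every coupling. This gives a
lower bound on the excess mass produced by each piece of the interaction,
and these gains can be added up over all time scales.

The main result is Theorem \ref{main}. For $W(t,x)=g(t)V(x)$, where
$g(t)\asymp(1+t)^{-\gamma}$, $\gamma>1$, and $V$ is as in Example
\ref{product}, it says that the critical coupling
$\alpha_c=\inf\{\alpha:D(\alpha)=0\}$ satisfies
\begin{equation}\label{table}
\begin{cases}
\alpha_c=0&\text{if } d=1\text{ and }\gamma\le3/2,\\
\alpha_c=\infty&\text{if }\gamma\ge2,\\
0<\alpha_c<\infty&\text{otherwise}.
\end{cases}
\end{equation}
Moreover, for $\gamma<2$ and large $\alpha$ the mean square displacement is
bounded uniformly in time. Unlike the Ising chain, the model has no
transition at $\gamma=2$. The theorem also covers interactions whose range
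grows like $t^\beta$. In that case the self-trapped path has mean square
displacement of order $T/\log T$, $T^{\xi-2}$, $\log T$ or $O(1)$, according
to the value of $\xi=\gamma+2\beta$. Positivity of $D$ for $\gamma>2$ or
$\xi>3$ is essentially known (cf. \cite{Sp2}, \cite{BS}, \cite{BP}), and is
included to complete the picture.

We proceed in the following order. Section 2 contains the hypotheses and the
basic inequality (Lemma \ref{basic}). In Section 3 we define self-trapping,
classify the parameters and bound the displacement from below. Section 4
gives the upper bounds. In Section 5 we prove finiteness of the mass, also
where the interaction between past and future is unbounded. Theorem
\ref{main} is stated and proved in Section 6. Appendix \ref{AppA} contains
an estimate for shifts of the path, and Appendix \ref{AppB} treats the field
with dispersion relation $|k|^\nu$.

\section{The polaron path measure}

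\subsection{Pair interactions}
Let $P$ be the law of standard Brownian motion $X=(X^1,\dots,X^d)$ with
$X_0=0$. For $\alpha,T>0$ we consider the probability measure
\[
\bP_T(dX)=\frac1{Z_T}\exp\Big(\alpha\iint_{0\le s<t\le T}
W(t-s,X_t-X_s)\,ds\,dt\Big)P(dX),
\]
with expectation $\bE_T$, where
\[
W(t,x)=\int_{\R^d}\cos(k\cdot x)\,w(t,k)\,dk,\qquad w\ge0 .
\]
A field with dispersion relation $\omega$ and form factor $v$ corresponds to
$w=|v(k)|^2e^{-t\omega(k)}$. Then $Z_T\,\bE_Te^{\mathrm{i}p\cdot X_T}$ is
the vacuum expectation of $e^{-TH(p)}$, where $H(p)$ is the fiber
Hamiltonian at total momentum $p$ (see \cite{Sp2}).

The following hypothesis says that at time lag $t$ the interaction has
strength $t^{-\gamma}$ and range $t^\beta$. It is in force throughout.

\begin{hypothesis}\label{hypo}
The function $w$ is radial in $k$. There are $\gamma>0$, $\beta,N\ge0$,
$c,k_0>0$ and a radial function $\hat V\ge0$ with
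$\int(1+|k|^2)\hat V\,dk<\infty$ such that, with $\tau=1+t$,
\begin{equation}\label{sandwich}
c\,|k|^N1_{\{|k|\le k_0\}}\le\tau^{\gamma-d\beta}\,w(t,\tau^{-\beta}k)
\le\hat V(k).
\end{equation}
If $\beta<1/2$, the function $V(x)=\int\cos(k\cdot x)\hat V(k)\,dk$
satisfies $0\le V(x)\le C(1+|x|)^{-2}$. If $\beta<1/2$ and $d=1$, then
$N=0$.
\end{hypothesis}

\begin{example}\label{product}
Let $W(t,x)=g(t)V(x)$, where $g(t)\asymp(1+t)^{-\gamma}$ and $V\ne0$ is a
non-negative, radial, positive definite Schwartz function, for instance a
Gaussian. Then Hypothesis \ref{hypo} holds with $\beta=N=0$.
\end{example}

\subsection{Conditionally negative definite actions}
We call a function $S$ of the path {\it admissible} if it has the
L\'evy--Khinchin form
\[
S(X)=\int\big[1-\cos k\cdot(X_t-X_s)\big]\,m(dk,ds,dt)
\]
with a finite positive measure $m$. We write $S\succeq S'$ if $S-S'$ is
admissible. For the probability measure proportional to $e^{-S}P$ we denote
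the expectation by $\la\cdot\ra$, the covariance by
$\la\cdot\,;\cdot\ra$ and the $L^2$-norm by $\|\cdot\|$. The measure $\bP_T$
is of this form, with $m=\alpha w(t-s,k)\,dk\,ds\,dt$. Its action is denoted
by $S_{[0,T]}$. {\it Linear functionals} are always real and continuous on
$C([0,T];\R^d)$.

\begin{lemma}\label{basic}
Let $S$ be admissible and put $\phi(F)=\la\cos F\ra=\la e^{\mathrm{i}F}\ra$.
Then $\phi>0$, and for all linear functionals $F,G$
\begin{equation}\label{rs}
\phi(F)^2\phi(G)^2\le\phi(F+G)\,\phi(F-G).
\end{equation}
That is, $\varepsilon=-\log\phi$ satisfies \eqref{almm}.
\end{lemma}

\begin{proof}
Expanding the exponential of the cosines in $e^{-S}$ represents $\phi(F)$ as
a positive combination of Gaussian characteristic functions. Hence $\phi>0$.

Let $X,X'$ be independent Brownian motions. Then $Y=(X+X')/2$ and
$Y'=(X-X')/2$ are independent, symmetric and equal in law. The kernel
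$K(Y,Y')=e^{-S(Y+Y')-S(Y-Y')}$ is a constant multiple of
\[
\exp\Big(2\int\cos k\cdot(Y_t-Y_s)\,\cos k\cdot(Y'_t-Y'_s)\,dm\Big).
\]
It is therefore positive semi-definite and even in each variable. Put
\[
B(f,g)=E[f(Y)K(Y,Y')g(Y')]\,/\,E[K(Y,Y')].
\]
Since $F(X)+G(X')=(F+G)(Y)+(F-G)(Y')$, we have
\[
\phi(F)\phi(G)=B\big(\cos(F+G),\cos(F-G)\big).
\]
In particular $\phi(F)=B(\cos F,\cos F)$ for every $F$. Now \eqref{rs} is
the Cauchy--Schwarz inequality for $B$.
\end{proof}

\begin{corollary}\label{mono}
{\rm(i)} For admissible $S$ and linear $F,G$,
\begin{equation}\label{gain}
\la F^2;1-\cos G\ra\ge\la F\sin G\ra^2 .
\end{equation}
{\rm(ii)} When $S$ increases in the order $\succeq$, the quantities $\|F\|$
and $\la1-\cos F\ra$ do not increase.
\end{corollary}

\begin{proof}
By \eqref{rs},
\begin{align*}
\la\cos F;\cos G\ra&=\tfrac12\big[\phi(G+F)+\phi(G-F)\big]-\phi(F)\phi(G)\\
&\ge\tfrac12\big[\phi(G+F)^{1/2}-\phi(G-F)^{1/2}\big]^2 .
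\end{align*}
Replace $F$ by $\epsilon F$ and compare the terms of order $\epsilon^2$.
This gives $\la F^2;1-\cos G\ra\ge\la F\sin G\ra^2/\phi(G)$, and (i) follows
because $\phi\le1$. For (ii), differentiate along the segment joining two
actions and use the signs of the two covariances just estimated.
\end{proof}

\begin{remark}
The duplication of variables is due to Ginibre \cite{Gi}, and (ii) is a form
of the inequalities of Fr\"ohlich and Park \cite{FP}. For Gaussian measures
on lattices, \eqref{rs} was proved by Regev and Stephens-Davidowitz
\cite{RS}, who used the same Cauchy--Schwarz step.
\end{remark}

\section{The effective mass and self-trapping}

Put
\[
\sigma(T)=\bE_T(X_T^1)^2,\qquad\sigma^*(T)=\sup_{t\le T}\sigma(t).
\]
Deleting parts of the action and applying Corollary \ref{mono}(ii) gives
\begin{equation}\label{apriori}
\bE_T(X^1_t-X^1_s)^2\le\sigma(t-s)\le t-s,\qquad
\sigma(T+T')\le\sigma(T)+\sigma(T').
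\end{equation}
Hence the diffusion constant $D(\alpha)=\lim_{T\to\infty}\sigma(T)/T$
exists. By the same corollary it is non-increasing in $\alpha$. The
effective mass $1/D(\alpha)$ is thus finite for $\alpha<\alpha_c$ and
infinite for $\alpha>\alpha_c$, where
\[
\alpha_c=\inf\{\alpha>0:D(\alpha)=0\}\in[0,\infty].
\]

The Hessian of $W(t,\cdot)$ at the origin is of order $(1+t)^{-\xi}$, with
$\xi=\gamma+2\beta$. For $\xi\le3$, replacing $W$ by its quadratic Taylor
polynomial suggests the growth rate
\[
R_\xi(T)=\begin{cases}
T/\log T,&\xi=3,\\ T^{\xi-2},&2<\xi<3,\\ \log T,&\xi=2,\\ 1,&\xi<2.
\end{cases}
\]

\begin{definition}
Let $\xi\le3$. The path is said to be self-trapped if
$\sigma(T)\asymp R_\xi(T)$ as $T\to\infty$ in the case $\xi\ge2$, and if
$\sigma$ is bounded in the case $\xi<2$.
\end{definition}

A self-trapped path has $D=0$. For $\beta<1/2$ we set
\[
\gamma_*=1+2\beta\quad(d\ge2),\qquad\gamma_*=\tfrac32+\beta\quad(d=1),
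\]
so that $1\le\gamma_*<2$. The parameters fall into four cases.

{\it Case} I: $\beta\ge1/2$ and $\xi\le3$; or $\beta<1/2$ and
$\gamma<\gamma_*$.

{\it Case} II: $\beta<1/2$, $\gamma_*<\gamma\le2$ and
$(\beta,\gamma)\ne(0,2)$.

{\it Case} III: $\beta\ge1/2$ and $\xi>3$; or $\beta<1/2$ and $\gamma>2$; or
$(\beta,\gamma)=(0,2)$.

{\it Case} IV: $\beta<1/2$ and $\gamma=\gamma_*$.

The lower bound required for self-trapping holds at every coupling.

\begin{proposition}\label{lower}
Let $\alpha>0$. If $\xi>3$, then $D(\alpha)>0$. If $2\le\xi\le3$, there is
$c>0$ such that $\sigma(T)\ge cR_\xi(T)$ for $T\ge2$.
\end{proposition}

The proof is given in Appendix \ref{AppA}.

\section{Upper bounds. Reduction to two halves of the path}

As in Dyson's treatment of the Ising chain \cite{Dy}, we cut $[0,T]$ into
halves and retain only a simple part of the interaction between them.

\subsection{The gain from one piece of the interaction}
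Let $\varrho$ be the uniform probability measure on the shell
$\{1/2\le|k|\le1\}$, and put
\[
U(x)=\int(1-\cos k\cdot x)\,\varrho(dk).
\]
Then $c\min(1,|x|^2)\le U(x)\le|x|^2$.

\begin{lemma}\label{response}
There is $C_0=C_0(d)$ such that, for every admissible action, every linear
functional $F$ and every vector $G=(G_1,\dots,G_d)$ of linear functionals,
\[
\la FG_1\ra^2\le C_0\big(\la F^2;U(G)\ra+\|F\|^2\|G\|^4\big).
\]
\end{lemma}

\begin{proof}
The quantity $Q=\la F^2;U(G)\ra$ is non-negative by \eqref{gain}. For
$\|G\|\ge1$ the claim follows from the Cauchy--Schwarz inequality, so let
$\|G\|\le1$. Since $\partial_1U(x)=\int k_1\sin(k\cdot x)\,d\varrho$,
inequality \eqref{gain} gives
\[
\la F\,\partial_1U(G)\ra^2\le\int\la F\sin k\cdot G\ra^2d\varrho\le Q .
\]
With $c_0=\int k_1^2\,d\varrho$ we have
\[
|c_0x_1-\partial_1U(x)|\le\int|k\cdot x-\sin k\cdot x|\,d\varrho
\le C|x|\,U(x)^{1/2}.
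\]
Therefore
$c_0|\la FG_1\ra|\le Q^{1/2}+C\|G\|\,\la F^2U(G)\ra^{1/2}$. It remains to
insert $\la F^2U(G)\ra=Q+\|F\|^2\la U(G)\ra\le Q+\|F\|^2\|G\|^2$.
\end{proof}

\subsection{Interpolation}
Fix $b>0$ with $b\ge\beta$, and put
\[
M=N+d,\qquad\gamma_b=\gamma+M(b-\beta),\qquad\xi_b=\gamma_b+2b .
\]
Let $T\ge1$ and $r=\Lambda T^b$, where $\Lambda\ge2^\beta/k_0$. Let
$\Omega\subset[0,T/2]\times[T/2,T]$ be a set of pairs $(s,t)$ with
$t-s\ge T/4$, and define
\[
\bar U=\frac1{|\Omega|}\iint_\Omega U\Big(\frac{X_t-X_s}r\Big)ds\,dt .
\]
On $\Omega$ and for $1/2\le r|k|\le1$, the left inequality in
\eqref{sandwich} gives $w(t-s,k)\ge c\,r^dT^{-\gamma}(T^\beta/r)^M$. Hence
\begin{equation}\label{J}
S_{[0,T]}\succeq S_{[0,T/2]}+S_{[T/2,T]}+J\bar U,\qquad
J=c\,\alpha\Lambda^{-M}|\Omega|\,T^{-\gamma_b},
\end{equation}
with $c$ independent of $\alpha,\Lambda,T$. For $0\le\theta\le J$, a
subscript $\theta$ will refer to the action
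$S_{[0,T/2]}+S_{[T/2,T]}+\theta\bar U$. At $\theta=0$ the increments on the
two halves are independent, each with law $\bP_{T/2}$. For linear $F$,
\begin{equation}\label{flow}
\frac d{d\theta}\|F\|_\theta^2=-\la F^2;\bar U\ra_\theta\le0,\qquad
\bE_TF^2\le\|F\|_J^2 .
\end{equation}

\subsection{A recursion over time scales}
Let $\bar X_I$ be the time average of $X^1$ over an interval $I$, and put
\[
e(T)=\bE_T(X^1_T-\bar X_{[0,T]})^2,\qquad e^*(T)=\sup_{t\le T}e(t).
\]
By time reversal, $e(T)=\bE_T(X^1_0-\bar X_{[0,T]})^2$ as well. Together
with \eqref{apriori} and the triangle inequality, this gives
$e^*\le\sigma^*\le4e^*$.

\begin{lemma}\label{doubling}
For $T\ge1$, with $C$ independent of $\alpha,\Lambda,T$,
\[
e(T)\le e(T/2)+C\,\frac{e^*(T/2)^{3/2}}{r}
+C\alpha^{-1}\Lambda^{M+2}\,T^{\xi_b-2}.
\]
\end{lemma}

\begin{proof}
Let $I_1,\dots,I_4$ be the consecutive quarters of $[0,T]$ and take
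$\Omega=(I_1\times I_3)\cup(I_2\times I_4)$. The average of $X^1_t-X^1_s$
over $\Omega$ is $H=\bar X_{[T/2,T]}-\bar X_{[0,T/2]}$. Put
\[
F=X^1_T-\bar X_{[0,T]},\qquad y(\theta)=\|F\|_\theta^2-e(T/2).
\]
The functional $F-H/2=X^1_T-\bar X_{[T/2,T]}$ involves only increments on
the right half. Hence $\|F-H/2\|^2_\theta\le e(T/2)$, and expanding the
square gives
\[
\la FH\ra_\theta\ge y(\theta).
\]
Write $E=e^*(T/2)$. By \eqref{apriori} and \eqref{flow}, every increment of
$X^1$, and so also $F$, has squared norm at most $2\sigma^*(T/2)\le8E$. We
apply Lemma \ref{response} to $G=(X_t-X_s)/r$, average over $\Omega$ and use
Jensen's inequality. As long as $y\ge0$, we obtain
\[
\frac{y^2}{r^2}\le-C_0\,y'+C\frac{E^3}{r^4}.
\]
Suppose that $y(J)>(2C)^{1/2}E^{3/2}/r$. Since $y$ is non-increasing, we
then have $-y'\ge y^2/(2C_0r^2)$ on all of $[0,J]$, whence
$y(J)\le2C_0r^2/J$. In either case the claim follows from \eqref{J} and
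$e(T)\le e(T/2)+y(J)$.
\end{proof}

Put $E_n=e^*(2^n)$ and $x_n=E_n/(\Lambda^24^{nb})$ for $n\ge0$. By the
lemma,
\begin{equation}\label{recE}
E_{n+1}\le(1+C_1\sqrt{x_n})\,E_n+C_1\alpha^{-1}\Lambda^{M+2}\,2^{n(\xi_b-2)}.
\end{equation}
Define $\eta>0$ by $1+C_1\sqrt\eta=2^b$. It depends on neither $\alpha$ nor
$\Lambda$, and
\begin{equation}\label{recx}
x_n\le\eta\quad\Longrightarrow\quad
x_{n+1}\le2^{-b}x_n+C_1\alpha^{-1}\Lambda^M2^{n(\gamma_b-2)}.
\end{equation}

\begin{proposition}\label{improve}
Let $\gamma_b<2$ and $\xi_b<3$. If $\sigma(T)=O(T^{2b})$, then
$\sigma(T)=O(R_{\xi_b}(T))$.
\end{proposition}

\begin{proof}
Choose $\Lambda$ so large that $x_n\le\eta$ for all $n$. By \eqref{recx},
$x_n$ tends to zero geometrically, so $\prod_n(1+C_1\sqrt{x_n})<\infty$.
Now \eqref{recE} gives $E_n\le C\sum_{j\le n}2^{j(\xi_b-2)}$.
\end{proof}

\subsection{Coupling the two ends}
In the next two proofs we also use \eqref{J} with
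\[
\Omega=[0,\delta T]\times[(1-\delta)T,T],\qquad0<\delta\le1/4 .
\]
Let $F=X^1_T$, $f=\|F\|_\theta$ and $G=X_t-X_s$ for $(s,t)\in\Omega$. Then
$\sigma(T)\le f^2\le T$ and $\|F-G_1\|_\theta\le2\sigma^*(\delta T)^{1/2}$.
Consequently,
\begin{equation}\label{close}
\sigma(T)>64\,\sigma^*(\delta T)\quad\Longrightarrow\quad
\|F-G_1\|_\theta\le f/4\quad\text{for all }\theta\in[0,J].
\end{equation}

\begin{proposition}\label{start}
We have $\sigma(T)=O(T^{2b})$ in each of the following situations:
{\rm(i)} $b\ge1/2$; {\rm(ii)} $\gamma_b\le2$ and $\alpha$ is large enough;
{\rm(iii)} $\gamma_b<1+2b$.
\end{proposition}

\begin{proof}
Part (i) is contained in \eqref{apriori}. For (ii), fix $\Lambda$ with
$\Lambda^2\ge1/\eta$, so that $x_0\le\eta$. If
$C_1\alpha^{-1}\Lambda^M\le(1-2^{-b})\eta$, then \eqref{recx} gives
$x_n\le\eta$ for all $n$.

For (iii) we may assume $b<1/2$. Fix $\Lambda$, and fix $\delta$ with
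$64\,\delta^{2b}\le1$. Then $J\asymp T^{2-\gamma_b}$ grows like a power of
$T$, and $T/(Jr^2)\to0$. We first show that
\begin{equation}\label{small}
\sup_{J/2\le\theta\le J}\la\bar U\ra_\theta\to0,\qquad T\to\infty .
\end{equation}
By Corollary \ref{mono}(ii) it suffices to consider the action
$\theta\bar U$ alone. For this action, non-negativity of the relative
entropy with respect to $P$ gives the first inequality in
\[
\theta\la\bar U\ra\le-\log\int e^{-\theta\bar U}dP
\le4\epsilon^2\theta+C+\frac{CT}{\epsilon^2r^2}.
\]
The second is obtained by confining the Brownian path to the ball of radius
$\epsilon r$. As $\epsilon>0$ is arbitrary, \eqref{small} follows.

Now suppose that $\sigma(T)>\max\{r^2,64\sigma^*(\delta T)\}$. By
\eqref{close}, $\|F1_{\{|G_1|\le f/4\}}\|_\theta\le f/2$. On the event
$|G_1|>f/4$ we have $U(G/r)\ge c$, because $f\ge r$. Hence, for large $T$
and $\theta\ge J/2$,
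\[
\la F^2;\bar U\ra_\theta\ge\big(\tfrac34c-\la\bar U\ra_\theta\big)f^2
\ge\tfrac12cf^2 .
\]
By \eqref{flow}, $\sigma(T)\le Te^{-cJ/4}$, which contradicts
$\sigma(T)>r^2$ for large $T$. Thus
\[
\sigma(T)\le\max\{\Lambda^2T^{2b},\,64\sigma^*(\delta T)\},\qquad T\ge T_1 .
\]
Choose $K\ge\Lambda^2$ such that $\sigma(T)\le KT^{2b}$ on $[0,T_1]$. By the
choice of $\delta$, this bound extends inductively to each interval
$[0,\delta^{-j}T_1]$.
\end{proof}

\begin{proposition}\label{marginal}
If $b\ge1/2$ and $\xi_b=3$, then $\sigma(T)=O(T/\log T)$ for every
$\alpha>0$.
\end{proposition}

\begin{proof}
Take $\delta=1/128$ and suppose that $\sigma(T)>64\sigma^*(\delta T)$. By
\eqref{close} and rotation invariance, $\la FG_1\ra_\theta\ge\frac34f^2$ and
$\|G\|^2_\theta\le2df^2$. Also $f^2/r^2\le\Lambda^{-2}$. For a large fixed
$\Lambda$, Lemma \ref{response} applied to $G/r$ therefore gives
$-\frac d{d\theta}f^2\ge cf^4/r^2$. We have $f^2=2\sigma(T/2)$ at
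$\theta=0$, and $J/r^2\asymp1/T$. Integrating, we see that for each $T\ge1$
\[
\text{either}\quad\frac T{\sigma(T)}\ge\frac{T/2}{\sigma(T/2)}+c'
\qquad\text{or}\quad\sigma(T)\le64\,\sigma^*(T/128).
\]
Choose $T_1\ge1$ such that $2\log(2+T/128)\ge\log(2+T)$ for $T\ge T_1$. Let
$K\ge\max\{\log(2+T_1),1/c'\}$. The bound $\sigma(T)\le KT/\log(2+T)$ holds
on $[0,T_1]$, and its right-hand side is increasing. Either alternative
carries it from $[0,T/2]$ to $T\ge T_1$, so it holds for all $T$.
\end{proof}

\section{The interaction between the past and the future}

In this section $\beta<1/2$ and $\gamma>\gamma_*$. We seek lower bounds on
$D$. By \eqref{sandwich} and Corollary \ref{mono}(ii) we may assume that
$W(t,x)=\tau^{-\gamma}V(x/\tau^\beta)$, and hence that
\begin{equation}\label{Wbound}
0\le W(t,x)\le C\tau^{-\gamma}\,\Pi(x/\tau^\beta),\qquad\Pi(x)=(1+|x|)^{-2}.
\end{equation}

A {\it past} is a measurable map $\zeta:(-\infty,0]\to\R^d\cup\{\infty\}$.
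With the convention $W(t,\infty)=0$, put
\[
I_\zeta(X)=\alpha\int_0^Tdu\int_{-\infty}^0W(u-s,X_u-\zeta_s)\,ds .
\]
Since $\gamma>1$, we have $0\le I_\zeta\le C\alpha T$. Let $\bP_T^\zeta$ be
the probability measure proportional to $e^{I_\zeta}\bP_T$. The past
$\zeta\equiv\infty$ gives $\bP_T$ itself. Let $\cF_u$ be generated by the
path up to time $u$. Under $\bP^\zeta_T$ and given $\cF_u$, the shifted path
$X_{u+\cdot}-X_u$ has law $\bP^{\zeta'}_{T-u}$ for some past $\zeta'$.
Similarly, the part of any $I_\zeta$ accumulated after time $u$ is a
functional of the same type of the shifted path.

Fix $0<\kappa<\min(d,2)/2$. Choose $p\ge2$ so large that
$\kappa'=\kappa(1-1/p)^{-2}$ is still less than $\min(d,2)/2$. For a finite
horizon $T_0$ define
\[
A=\sup\big\{\bE^\zeta_T\,e^{pI_{\zeta'}}:\ T\le T_0,\ \zeta,\zeta'
\text{ pasts}\big\}\in[1,\infty).
\]

\begin{lemma}\label{spread}
For $0<u\le T\le T_0$ we have $\sigma(T)\ge T/A$. Moreover, for all pasts
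$\zeta$, all $y\in\R^d$ and all $r>0$,
\begin{equation}\label{spreading}
\bE^\zeta_T\,\Pi\Big(\frac{X_u-y}r\Big)\le CA^3\Big(\frac{r^2}u\Big)^\kappa,
\end{equation}
with $C$ independent of $\alpha$ and $T_0$.
\end{lemma}

\begin{proof}
Write $\bP_s\otimes\bP_{T-s}$ for the law of the concatenation of two
independent paths. Then $\bP_T$ is proportional to
$e^I\,\bP_s\otimes\bP_{T-s}$, where $I\ge0$ is the interaction between the
two parts. Treating the first part as a past, we see that $e^{pI}$ has
expectation at most $A$ under the product law. In particular,
\begin{equation}\label{Z}
Z_T\le AZ_sZ_{T-s}.
\end{equation}

We use the Poisson representation of \cite{MV} and \cite{BP}. Given $X$ with
law $\bP_T$, sample a Poisson family of intervals $(s,t)\subset[0,T]$ with
intensity $\alpha W(t-s,X_t-X_s)\,ds\,dt$. Call a time {\it free} if it lies
in none of them, and let $\ell$ be the measure of the set of free times.
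Given the intervals $(s_i,t_i)$, the path has $P$-density proportional to
$\prod_iW(t_i-s_i,X_{t_i}-X_{s_i})$. So $X_T$ is conditionally the sum of a
centered Gaussian vector with covariance $\ell\,\mathrm{Id}$ and an
independent vector. A time $s$ is free with probability
$Z_sZ_{T-s}/Z_T\ge1/A$. Hence $\sigma(T)\ge\bE_T\ell\ge T/A$.

Next let $2t\le T_0$ and $0\le s\le t$. Under $\bP_{2t}$ the times $s$ and
$s+t$ are both free with probability $Z_sZ_tZ_{t-s}/Z_{2t}\ge A^{-2}$, by
\eqref{Z}. Given this event, the configuration between them is distributed
as under $\bP_t$. On the other hand, the free times $s\le t$ for which
$[s,t]$ contains free time of measure at most $\lambda$ form a set of
measure at most $\lambda$. Integration over $s$ gives
\[
\bP_t(\ell\le\lambda)\le A^2\lambda/t .
\]
Since $\Pi(x)\le|x|^{-2\kappa'}$, $2\kappa'<d$ and $\kappa'<1$, it follows
that
\[
\sup_y\bE_t\,\Pi\Big(\frac{X_t-y}r\Big)\le Cr^{2\kappa'}\bE_t\,\ell^{-\kappa'}
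\le CA^2(r^2/t)^{\kappa'}.
\]
With $t=u/2$, this also bounds the expectation of $\Pi((X_u-y)/r)$ under
$\bP_{u/2}\otimes\bP_{T-u/2}$. The density of $\bP_T$ with respect to this
measure, and that of $\bP_T^\zeta$ with respect to $\bP_T$, both have
$L^p$-norm at most $A^{1/p}$. As $\Pi\le1$, two applications of H\"older's
inequality give \eqref{spreading}.
\end{proof}

We shall use Khasminskii's lemma \cite{Kh} in the following form. If
$v\ge0$ is adapted and $E[\int_s^{a'}v\,du\,|\,\cF_s]\le q<1$ for all
$s\in[a,a']$, then
\begin{equation}\label{khas}
E\Big[\exp\int_a^{a'}v\,du\,\Big|\,\cF_a\Big]\le\frac1{1-q}.
\end{equation}
Indeed, the $n$-th time-ordered term of the exponential series has
conditional expectation at most $q^n$.

\begin{proposition}\label{finite}
Let $\beta<1/2$. Then $D(\alpha)>0$ in each of the following situations:
{\rm(i)} $\gamma>2$; {\rm(ii)} $\gamma>\gamma_*$ and $\alpha$ is small
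enough; {\rm(iii)} $(\beta,\gamma)=(0,2)$.
\end{proposition}

\begin{proof}
By Lemma \ref{spread} it suffices to bound $A$ uniformly in $T_0$. In (i)
this is immediate, since $I_\zeta\le C\alpha$.

(ii) We have $\gamma_*=2-\frac12\min(d,2)(1-2\beta)$, so $\kappa$ can be
chosen with $\gamma>2-\kappa(1-2\beta)$. By \eqref{Wbound} and
\eqref{spreading},
\[
p\,\bE^\zeta_TI_{\zeta'}\le C\alpha A^3\int_0^\infty
(1+t)^{-\gamma+2\beta\kappa}\int_0^tu^{-\kappa}du\,dt=C_2\alpha A^3,
\]
with $C_2<\infty$ independent of $\alpha$ and $T_0$. The same bound holds,
given $\cF_s$, for the part of $I_{\zeta'}$ after time $s$. If
$\alpha\le1/(24C_2)$, then \eqref{khas} shows that $A\le2$ implies
$A\le3/2$. For fixed $T_0$, the function $\log A$ is Lipschitz continuous in
$\alpha$, because all exponents involved are $\alpha$ times uniformly
bounded functionals. Also $A=1$ at $\alpha=0$. Hence $A\le3/2$ for all
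$\alpha\le1/(24C_2)$.

(iii) Now constants may depend on $\alpha$, but not on $T_0$. Take
$\kappa=1/4$. Let $\chi(u)$ be the supremum of $\bE^\zeta_T\Pi(X_u-y)$ over
$\zeta$, $y$ and $T\in[u,T_0]$, and set $\chi(u)=0$ for $u>T_0$. By
\eqref{spreading} and by \eqref{logspread} in Appendix \ref{AppA},
\begin{equation}\label{two}
\chi(u)\le C\min\big\{(\log(2+u))^{-1/2},\ A^3u^{-1/4}\big\}.
\end{equation}
Let $a\le s\le a'$. Given $\cF_s$, the expected contribution of the times in
$[s,a']\cap[0,T]$ to $pI_{\zeta'}$ is at most
\[
C\int_s^{a'}\frac{\chi(u-s)}{1+u}\,du\le
C\int_0^{a'}\frac{\chi(u)}{a+u}\,du=:q(a,a').
\]
Put $L=2^{24}$. The first bound in \eqref{two} gives $a_0\ge1$, independent
of $T_0$, such that $q(a,La)\le1/2$ for $a\ge a_0$. The second gives
$q(a,\infty)\le1/2$ for $a\ge CA^{12}$. Divide the time axis into $[0,a_0]$,
at most $C+12\log A/\log L$ intervals of the form $[a,La]$, and a half-line
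on which the second bound applies. The first interval contributes a bounded
amount to $pI_{\zeta'}$. By \eqref{khas}, each of the others contributes a
factor of at most $2$ to the exponential moment. Thus
\[
A\le C\,2^{12\log A/\log L}=CA^{1/2}.
\]
Since $A$ is finite, $A\le C^2$.
\end{proof}

\section{The phase diagram}

\begin{theorem}\label{main}
Assume Hypothesis \ref{hypo}.
\begin{enumerate}
\item In Case {\rm I} the path is self-trapped for every $\alpha>0$. In
particular $\alpha_c=0$.
\item In Case {\rm II} we have $0<\alpha_c<\infty$, and the path is
self-trapped for all sufficiently large $\alpha$.
\item In Case {\rm III} we have $D(\alpha)>0$ for every $\alpha$, that is,
$\alpha_c=\infty$.
\item In Case {\rm IV} the path is self-trapped for all sufficiently large
$\alpha$. If, in addition, $d\le2$ and $N=0$, then $\alpha_c=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertion (3), and the inequality $\alpha_c>0$ in (2), follow from
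Propositions \ref{lower} and \ref{finite}. By Proposition \ref{lower},
self-trapping follows once we know that $\sigma=O(R_\xi)$.

Let $\beta\ge1/2$ and take $b=\beta$. For $\xi=3$ we apply Proposition
\ref{marginal}. For $\xi<3$ we have $\gamma<2$, and we apply Propositions
\ref{start}(i) and \ref{improve}.

Let $0<\beta<1/2$ and $\gamma=2$. Then $R_\xi(T)=T^{2\beta}$, and
Proposition \ref{start}(ii) with $b=\beta$ gives self-trapping for large
$\alpha$.

Let $\beta<1/2$ and $\gamma<2$. If $\beta>0$, put $b_0=\beta$. If $\beta=0$,
choose $b_0\in(0,1/2)$ so small that $\xi_{b_0}<2$, and also
$\gamma_{b_0}<1$ in the case $\gamma<1$. In both cases $\gamma_{b_0}<2$ and
$R_{\xi_{b_0}}=R_\xi$. By Proposition \ref{improve}, the path is
self-trapped as soon as
\begin{equation}\label{need}
\sigma(T)=O(T^{2b_0}).
\end{equation}
For large $\alpha$, this is Proposition \ref{start}(ii). If $d\ge2$ and
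$\gamma<\gamma_*$, it holds for every $\alpha$ by Proposition
\ref{start}(iii).

If $d=1$ and $\gamma<\gamma_*$, then $M=1$ and $\gamma_{1/2}=2-4\epsilon$
for some $\epsilon>0$. Suppose that $\sigma(T)=O(T^{2b})$ for some
$b\in[b_0,1/2]$. Since $\xi_b-2\le2b-4\epsilon$, Proposition \ref{improve}
gives the same bound with $\max(b-\epsilon,b_0)$ in place of $b$. Starting
from $b=1/2$, we reach \eqref{need} in finitely many steps.

Finally, in Case IV with $d\le2$ and $N=0$ we have
$\gamma_{1/2}=\gamma_*+d(\frac12-\beta)=2$. Proposition \ref{marginal} with
$b=1/2$ gives $D(\alpha)=0$ for every $\alpha>0$.
\end{proof}

Taking $\beta=N=0$ and using \eqref{apriori}, we obtain the statement
announced in the Introduction.

\begin{corollary}
For the interactions of Example \ref{product} with $\gamma>1$, the critical
coupling satisfies \eqref{table}. If $\gamma<2$ and $\alpha$ is large, or if
$d=1$, $\gamma<3/2$ and $\alpha>0$, then
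\[
\sup_{T}\ \sup_{s,t\le T}\ \bE_T|X_t-X_s|^2<\infty .
\]
\end{corollary}

\begin{remark}
The dressed dispersion relation
$\cE(p)=-\lim_TT^{-1}\log\bE_Te^{\mathrm{i}p\cdot X_T}$ exists by Corollary
\ref{mono}(ii) and subadditivity. It satisfies \eqref{almm} by Lemma
\ref{basic}. Iterating the special case $\phi(2F)\ge\phi(F)^4$ of \eqref{rs}
gives $\phi(F)\ge e^{-\|F\|^2/2}$, so that
$0\le\cE(p)\le D(\alpha)|p|^2/2$. For $\alpha>\alpha_c$, the function $\cE$
therefore vanishes identically.
\end{remark}

\begin{remark}
Two questions are left open. We do not decide whether $\alpha_c>0$ in the
remaining part of Case IV. In Case II we prove that $D(\alpha)=0$ for all
$\alpha>\alpha_c$, but we obtain the exact order of $\sigma$ only for large
$\alpha$, and we do not describe the behavior at $\alpha_c$.
\end{remark}

\appendix
\section{Shifts of the path. Proof of Proposition \ref{lower}}\label{AppA}

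Here \eqref{almm} is applied to the action itself. The use of two opposite
shifts is familiar from Pfister's argument \cite{Pf}.

Let $h:[0,T]\to\R$ be Lipschitz with $h(0)=0$. We identify it with a path in
the first coordinate direction and put
\[
\mathcal Q(h)=\int\dot h^2\,dt+
\iint\frac{(h_t-h_s)^2}{(1+|t-s|)^\xi}\,ds\,dt .
\]
Apply \eqref{almm} to $1-\cos$, and use
$\int|k|^2w(t,k)\,dk\le C(1+t)^{-\xi}$. For $S=S_{[0,T]}$ this gives
\begin{equation}\label{second}
\tfrac12\big[S(X+h)+S(X-h)\big]\le S(X)+C\mathcal Q(h),
\end{equation}
where $C$ may depend on $\alpha$. By the Cameron--Martin formula, the laws
of $X\pm h$ have $P$-densities
\[
\rho_\pm=Z^{-1}\exp\Big(-S(X\mp h)\pm\int\dot h\,dX^1
-\tfrac12\int\dot h^2dt\Big),\qquad Z=\int e^{-S}dP .
\]
Thus $\int\sqrt{\rho_+\rho_-}\,dP\ge e^{-C\mathcal Q(h)}$, and so
$\int(\sqrt{\rho_+}-\sqrt{\rho_-})^2dP\le2C\mathcal Q(h)$. Let
$\Psi=\psi(X^1_u)$, where $\psi\in C^1(\R)$ has a bounded derivative. The
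Cauchy--Schwarz inequality gives
\[
\Big(\int\Psi\,(\rho_+-\rho_-)\,dP\Big)^2
\le4C\mathcal Q(h)\int\Psi^2(\rho_++\rho_-)\,dP .
\]
Replacing $h$ by $\epsilon h$ and letting $\epsilon\to0$, we obtain
\begin{equation}\label{CR}
h_u^2\,\la\psi'(X^1_u)\ra^2\le C\mathcal Q(h)\,\la\psi(X^1_u)^2\ra .
\end{equation}

With $\psi(x)=x$ and $u=T$ this reads $\sigma(T)\ge c\,h_T^2/\mathcal Q(h)$.
For $h_t=t$ we have
\[
\mathcal Q(h)\le T+2T\int_0^Tt^2(1+t)^{-\xi}dt,
\]
which proves Proposition \ref{lower} for $\xi>2$. For $\xi=2$ and $u\ge2$
take
\[
h_t=\Big(1-\frac{\log(1+|t-u|)}{\log u}\Big)_+ .
\]
Then $h_u=1$, and $h$ vanishes on $(-\infty,0]$. Moreover
$\mathcal Q(h)\le C/\log u$, even if the integrals are taken over the whole
line. Indeed, the double integral is bounded by a constant times the
Dirichlet integral of the radial extension of $h$ to the plane. The choice
$u=T$ completes the proof of Proposition \ref{lower}.

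Finally, let $(\beta,\gamma)=(0,2)$ and consider the measure $\bP_T^\zeta$ of
Section 5. Its action $S_{[0,T]}-I_\zeta$ satisfies \eqref{second} for the
last $h$, with $\mathcal Q$ taken over the whole line and $C$ independent of
$\zeta$. Hence \eqref{CR} holds for $\bP_T^\zeta$. With
$\psi(x)=\arctan(x-y^1)$ it gives
\begin{equation}\label{logspread}
\bE^\zeta_T\,\Pi(X_u-y)\le C(\log(2+u))^{-1/2},\qquad u\le T,
\end{equation}
the case $u<2$ being trivial.

\section{A field with a power-law dispersion relation}\label{AppB}

Let $d\ge2$ and
\[
\omega(k)=|k|^\nu,\qquad|v(k)|^2=|k|^{a-d}\varphi(k),\qquad a>\nu>0 .
\]
Here $\varphi\ge0$ is radial, bounded, compactly supported and bounded away
from zero near the origin. The condition $a>\nu$ means that
$\int|v|^2/\omega\,dk<\infty$. With $\beta=1/\nu$ and $\gamma=a/\nu$, the
middle term of \eqref{sandwich} equals
\[
|k|^{a-d}\varphi(\tau^{-\beta}k)\,e^{-(t/\tau)|k|^\nu}.
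\]
The lower bound holds with $N=(a-d)_+$. Since
$\varphi(k)\le Ce^{-|k|^\nu}$, the upper bound holds with
$\hat V=C|k|^{a-d}e^{-|k|^\nu}$. If $\nu>2$, then $a>2$ and we may take
$\hat V=C|k|^{2-d}e^{-|k|^2}$ instead. The corresponding $V$ is a Gaussian
for $d=2$, and the convolution of $|x|^{-2}$ with a Gaussian for $d\ge3$.
Thus Hypothesis \ref{hypo} holds, with $\xi=(a+2)/\nu$, and Theorem
\ref{main} takes the following form.

\begin{corollary}
Let $\nu\le2$. The path is self-trapped at every coupling if $a\le3\nu-2$,
and the effective mass is finite at every coupling if $a>3\nu-2$.

Let $\nu>2$. The path is self-trapped at every coupling if $a<\nu+2$. If
$\nu+2<a\le2\nu$, then $0<\alpha_c<\infty$. If $a>2\nu$, the effective mass
is finite at every coupling.
\end{corollary}

\end{document}
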